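\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}

\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}

\def\co{\colon\thinspace}

\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\WW}{\mathcal W}
\newcommand{\rmd}{\mathrm d}
\newcommand{\rme}{\mathrm e}
\newcommand{\rmi}{\mathrm i}
\newcommand{\can}{\mathrm{can}}

\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\Int}{Int}

\begin{document}

\title[Sharp Lagrangian non-squeezing]{Sharp Lagrangian non-squeezing and systolic inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Suppose that a neighbourhood of the unit cosphere bundle of a closed Finsler manifold of dimension $n\geq2$ embeds symplectically into $B^{2m}\times\C^{n-m}$, where $B^{2m}$ is the unit ball. We prove that the homological systole is at most $\pi/2$, and at most $\pi/3$ if $m>n/2$. This is optimal for all $m$ and $n$. We also prove the conjecture that the Lagrangian capacity of the unit ball, defined with all closed Lagrangian submanifolds, equals $\pi/2$.
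\end{abstract}

\maketitle

\section{Introduction\label{intro}}

Take the flat hexagonal $2$-torus whose shortest closed geodesics have length $\pi/3$. Its open unit codisc bundle fits into the unit ball of $\C^2$: in action-angle coordinates the fibre becomes an ellipse inscribed in the moment triangle. We show that no closed manifold of dimension $n\geq2$ does better in the unit ball of $\C^n$, whatever its topology and its metric. More generally, we find the optimal bound for each of the domains
\[
Z^m:=B^{2m}\times\C^{n-m},\qquad 1\leq m\leq n,
\]
which decrease from the open unit cylinder $Z=Z^1$ to the open unit ball $B=Z^n$.

Let $Q$ be a closed connected manifold of dimension $n\geq2$ with a Riemannian or Finsler metric $F$. The {\bf homological systole} $\sys(F)$ is the infimum of the lengths of loops that are non-zero in $H_1(Q;\R)$. It is infinite if there are none. For a Riemannian metric $g$ it is at least the length $\inf(g)$ of the shortest non-trivial closed geodesic, and the ratio of the two can be arbitrarily large. Our main result, Theorem \ref{main}, says that if a neighbourhood of the unit cosphere bundle embeds symplectically into $Z^m$, then
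\[
\sys(F)\leq
\begin{cases}
\pi/2&\text{if $m\leq n/2$},\\
\pi/3&\text{if $m>n/2$},
\end{cases}
\]
and $\sys(F)\leq\pi/(m+1)$ if $Q$ is aspherical. For no $m$ and $n$ can any of these constants be lowered, not even as a bound for $\inf(g)$, see Proposition \ref{sharp}. In Corollary \ref{displace} we deduce that every symplectic image of the unit codisc bundle in $\C^n$ has displacement energy at least $2\sys(F)$.

The inequality $\inf(g)\leq\pi/2$ for the cylinder is due to Zehmisch, whose proof \cite[Corollary 3.3]{zeh14} assumes that no closed geodesic is contractible. For arbitrary Riemannian metrics he showed in \cite{zeh13} that $\inf(g)$ is at most the displacement energy of the zero section of an embedded codisc bundle, which gives $\inf(g)\leq\pi$ in $Z$ and in $B$. Cieliebak and Mohnke \cite{cm18} obtained $\inf(g)\leq\pi/(n+1)$ for codisc bundles in $B$, and even in $\CP^n$, under the assumption of non-positive curvature.

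Our proof also computes a capacity. Write $\inf(L)$ for the infimum of the positive symplectic areas of discs with boundary on a Lagrangian submanifold $L$, and set
\[
a_L(Z^m):=\sup\{\inf(L)\,|\,\text{$L\subset Z^m$ closed Lagrangian submanifold}\}.
\]
If only tori are admitted, the value on $B$ is $\pi/n$ by \cite{cm18}. Faisal and Li \cite{fl26} extended this to oriented aspherical spin manifolds, and computed the resulting capacity for convex and concave toric domains. Without a topological restriction, Swoboda and Ziltener \cite{sz12,sz13} proved $\pi/2\leq a_L(B)\leq a_L(Z)=\pi$. The value $a_L(B)$ is listed as unknown in \cite{zeh14}, and the conjecture that it is $\pi/2$ is recorded in \cite[Section 1.2]{fl26}. In Theorem \ref{capacity} we prove
\[
a_L(Z^m)=
\begin{cases}
\pi&\text{if $m\leq n/2$},\\
\pi/2&\text{if $m>n/2$}.
\end{cases}
\]

Both results come from holomorphic discs in the class of a line in $\CP^m\times\C^{n-m}$. As in Gromov's argument \cite{gr85}, such discs have to bubble. Like Faisal and Li, who build on Fukaya's approach \cite{fu06}, we exploit the rotations of the disc. The new step is a parity argument, valid for every $L$, which forces bubbling at two different boundary points as soon as $m>n/2$. It needs neither transversality nor gluing for the disc bubbles.

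\section{Producing the discs\label{discs}}

Let $n\geq2$, let $\lambda_0=\frac12(\mathbf x\,\rmd\mathbf y-\mathbf y\,\rmd\mathbf x)$, and denote the closed unit disc by $D$. In this section and the next, $(X,\omega=\rmd\lambda)$ is a connected exact symplectic manifold obtained from $Z^m$ by replacing a compact domain with another one, such that $\lambda=\lambda_0$ outside a compact set. The basic example is $X=Z^m$. Let $L\subset X$ be a closed connected Lagrangian submanifold.

The ball $B^{2m}$ is symplectomorphic to the complement of a hyperplane in $\CP^m$, where lines have area $\pi$. Adding $H=\CP^{m-1}\times\C^{n-m}$ to $X$ gives a symplectic manifold $Y$ that agrees with $\CP^m\times\C^{n-m}$ outside a compact subset of $X$. A sphere in $Y$, or a disc with boundary on $L$, has area
\begin{equation}\label{areaformula}
\omega(u)=\lambda(\partial u)+\pi\,u\cdot H.
\end{equation}

\begin{thm}\label{tool}
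Assume one of the following:
\begin{itemize}
\item[(a)] $k=1$;
\item[(b)] $k=2$ and $m=\lfloor n/2\rfloor+1$;
\item[(c)] $k=m$ and $L$ is aspherical.
\end{itemize}
Let $J_N$ be a tame almost complex structure defined near a compact set $N\subset X\setminus L$. Then there are a tame almost complex structure $J$ on $Y$ with $J=J_N$ on $N$ and $J$-holomorphic discs $u_0,\ldots,u_k\co(D,\partial D)\to(Y,L)$ such that $u_1,\ldots,u_k$ lie in $X$,
\[
\lambda(\partial u_j)\neq0\quad\text{for $j=0,\ldots,k$},\qquad\text{and}\qquad
\sum_{j=0}^k\omega(u_j)\leq\pi.
\]
\end{thm}

We set up the moduli space here and finish the proof in Section \ref{bubbles}.

Let $z''$ be the coordinate on $\C^{n-m}$. Choose $R$ so large that $Y_\infty=\{|z''|\geq R\}$ lies in the standard part of $Y$ and misses $L\cup N$. This set is empty if $m=n$. Identify a neighbourhood of $L$ with a complexification of $L$ in such a way that the complex structure is $\omega$-compatible along $L$, and hence tame nearby. Each point of $L$ then has a holomorphic chart in which $L$ is $\R^n$. Extend this structure from a small compact neighbourhood $U_L$ of $L$ to a tame structure on $Y$ that equals $J_N$ on $N$ and is standard near $H\cup Y_\infty$. Let $J$ be a generic tame structure that agrees with this one outside the relatively compact open set
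\[
O=Y\setminus(U_L\cup N\cup H\cup Y_\infty).
\]

The hypersurface $H$ is $J$-complex. So a holomorphic curve not contained in $H$ meets it with positive local indices, and index one means transversality \cite[Proposition 7.1]{cm07}. Apply the maximum principle to $z''$ and use unique continuation. This shows that a holomorphic sphere, or disc with boundary on $L$, either lies in a slice $\CP^m\times\{z''\}\subset Y_\infty$, or stays in the compact set $Y\setminus\Int Y_\infty$ and maps no open set into $Y_\infty$.

Consider such a curve with $u\cdot H=1$. If it lies neither in $H$ nor in $Y_\infty$, then all points near its unique intersection with $H$ are injective points, and some of them are mapped to $O$. By the transversality argument of \cite[Sections 3.2 and 3.4]{ms12}, for generic $J$ all these curves are regular, also under the conditions that interior marked points lie on $H$ or on $L$. The remaining curves are standard lines in $Y_\infty$ or in $H$, and they are regular too. Indeed, along a line in $H$ the linearized operator is standard on $TH$ and induces a real Cauchy--Riemann operator on the normal line bundle, which has degree one. Any such operator is onto, and evaluation at two distinct points is an isomorphism on its kernel, cf.\ \cite{hls97}.

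For $r\geq0$ put $\Delta_r=\{|w|\geq r\}\cup\{\infty\}\subset\CP^1$. Consider pairs $(r,u)$, where $u\co\Delta_r\to Y$ is $J$-holomorphic and
\begin{itemize}
\item $t\mapsto u(r\rme^{\rmi t})$ is a contractible loop in $L$,
\item $u(\infty)\in H$, $u\cdot H=1$, and $u$ has Maslov index $2m+2$.
\end{itemize}
For $r=0$ this means that $u$ is a sphere of Chern number $m+1$ with $u(0)\in L$. By \eqref{areaformula} the area is always $\pi$. For $w$ near $\infty$ let $\hat u(w)$ be the component of $u(w)$ in the affine chart $\C^m=\CP^m\setminus\CP^{m-1}$. As $u$ is transverse to $H$, the limit
\[
\nu(u)=\lim_{w\to\infty}\hat u(w)/w\in\C^m\setminus\{0\}
\]
exists. The {\bf moduli space} $\WW$ consists of all such pairs with $|\nu(u)|=1$. Convergence in $\WW$ means convergence of $r$ and uniform convergence of $u((r+s)\rme^{\rmi t})$ for $(s,t)\in[0,\infty]\times\R$. The circle acts by $u(w)\mapsto u(\rme^{\rmi t}w)$. We have continuous maps
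\[
\nu\co\WW\to S^{2m-1},\qquad \ev\co\WW\to L,\quad\ev(r,u)=u(r).
\]
The first one is equivariant, so the action is free.

Write $E=\{r=0\}\subset\WW$. Setting $v(z)=u(r/z)$ identifies $\WW\setminus E$ with the space of all parametrized holomorphic discs $v\co(D,\partial D)\to(Y,L)$ with $v(0)\in H$ that satisfy the above topological conditions. The radius is recovered as $r=|\lim_{z\to0}z\hat v(z)|$. Hence $\WW\setminus E$ is a smooth manifold of dimension $n+2m$, on which $r$, $\nu$, $\ev$ and the action are smooth.

The first lemma is a variant of the degree argument in \cite{mcd91}. Degrees are taken modulo $2$ unless orientations are given.

\begin{lem}\label{degree}
$E$ is a closed manifold of dimension $n+2m-1$, and the map $(\ev,\nu)\co E\to L\times S^{2m-1}$ has odd degree.
\end{lem}

\begin{proof}
Let $\mathcal P$ be the space of unparametrized holomorphic spheres of area $\pi$ and Chern number $m+1$ with two distinct marked points, the second of which is mapped to $H$. It is a manifold of dimension $2n+2m-2$. Evaluation, followed by the projection $H\to\CP^{m-1}$, gives a map $\mathcal P\to Y\times\CP^{m-1}$.

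By \eqref{areaformula} the least positive area of a sphere is $\pi$, so there is no bubbling. The map is therefore proper over the set of pairs $(q,p)$ with $q\notin\{p\}\times\C^{n-m}$. This set is connected, as its complement has codimension $2m$. To find the degree take $q\in\Int Y_\infty$ if $m<n$, and $q\in H$ if $m=n$. A sphere in the preimage of $(q,p)$ lies in a slice, resp., in $H$. So the preimage is a single line, which is a regular point. Thus the degree is odd.

The transverse preimage of $L\times\CP^{m-1}$ is $E/S^1$. It is compact and maps to $L\times\CP^{m-1}$ with odd degree. This map is covered by the map of circle bundles $(\ev,\nu)$.
\end{proof}

The next lemma glues a constant disc to a sphere. This is a familiar degeneration, cf.\ \cite{fooo09}, and for our $J$ the proof is short.

\begin{lem}\label{gluing}
$\WW$ is a topological manifold with boundary $E$.
\end{lem}

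\begin{proof}
Let $(0,f)\in E$. Take a holomorphic chart about $f(0)$ in which $L$ is $\R^n$, and $\rho>0$ such that $f(\{|w|\leq2\rho\})$ lies in the chart. Let $\chi$ be a cut-off function supported in $\{|w|<2\rho\}$ and equal to $1$ near $\{|w|\leq\rho\}$. Consider maps $h\co\CP^1\to Y$ that are $W^{1,p}$-close to $f$, $p>2$, with $h(0)\in L$ and $h(\infty)\in H$. For small $r\in\R$ define, in the chart,
\[
a_j=\frac1{2\pi\rmi}\int_{|w|=\rho}\frac{h(w)}{w^{j+1}}\,\rmd w,
\qquad
T_rh(w)=\sum_{j\geq1}r^{2j}\,\overline{a_j}\,w^{-j}.
\]
Since $|a_j|\leq\mathrm{const}\cdot\rho^{-j}$, we have $T_rh=O(|r|)$ uniformly on $\{|w|\geq|r|\}$, and the restriction of $T_rh$ to $\{\rho\leq|w|\leq2\rho\}$ depends smoothly on $(r,h)$. The equation
\begin{equation}\label{glue}
\bar\partial_Jh+(\bar\partial\chi)\,T_rh=0
\end{equation}
is thus a smooth deformation of the Cauchy--Riemann equation, whose linearization at $f$ is onto. Its solutions $(r,h)$ near $(0,f)$ form a manifold on which $r$ is a submersion. Rescaling $w$ at $r=0$ shows that $(r,|\nu|)$ is a submersion as well. Hence the solutions with $r\geq0$ and $|\nu|=1$ form a manifold with boundary $\{r=0\}$.

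A solution is holomorphic on $\{|w|\leq\rho\}$, where it equals $\sum_{j\geq0}a_jw^j$ with $a_0\in\R^n$. So $u=h+\chi T_rh$ is $J$-holomorphic on $\Delta_r$ and real on $\{|w|=r\}$, and $(r,u)\in\WW$.

Conversely, let $(r,u)\in\WW$ be close to $(0,f)$ with $r>0$. Then $u$ maps the annulus $\{r\leq|w|\leq2\rho\}$ into the chart. By the boundary condition its Laurent coefficients satisfy $a_{-j}=r^{2j}\overline{a_j}$ for $j\geq0$. Hence $h=u-\chi\sum_{j\geq1}a_{-j}w^{-j}$ extends to a solution of \eqref{glue} close to $f$. The two constructions are continuous and mutually inverse.
\end{proof}

We use Gromov compactness in the following form, see \cite{fr08,ms12}. A sequence of holomorphic discs of bounded area with boundary on $L$ has a subsequence that converges in $C^\infty_{\mathrm{loc}}(D\setminus\Gamma)$ to a holomorphic disc. Here $\Gamma$ is the finite set of {\bf bubble points}, at which a positive amount of area concentrates. Attached to each of them is a stable tree of holomorphic spheres and discs with a non-constant component. Only spheres occur at interior points. The relative homology classes of all components add up to that of the discs in the subsequence.

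\begin{lem}\label{compact}
Let $v_i$ be a sequence in $\WW\setminus E$ without an accumulation point in $\WW$. Pass to a subsequence as above. Then $\emptyset\neq\Gamma\subset\partial D$, the radii $r_i$ have a positive limit, and discs as in Theorem \ref{tool} exist for every $k\leq\#\Gamma$.
\end{lem}

\begin{proof}
Let $v$ be the limit disc. Suppose that a non-constant sphere $f$ bubbles off. It takes up the whole area $\pi$. So $v$ is a constant in $L$, and $f$ is the only bubble. Because $v_i(0)\in H$ we get $\Gamma=\{0\}$. Thus $v_i(z_i+\varepsilon_iz)\to f(z)$ for some $z_i,\varepsilon_i\to0$, and $f(\infty)=v$.

The sphere $f$ meets $H$ transversely at a finite point, while $v_i$ meets $H$ only at $0$. Hence $z_i/\varepsilon_i$ converges, and we may assume $z_i=0$. Then $r_i/\varepsilon_i$ tends to $|\lim_{z\to0}z\hat f(z)|>0$, so we may assume $\varepsilon_i=r_i$. No area is lost on the annuli between $f$ and $v$, so their images shrink to a point \cite[Section 4.7]{ms12}. The sequence therefore converges in $\WW$ to the sphere $f(1/w)$, a contradiction.

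So all non-constant bubbles are discs, and $\Gamma\subset\partial D$. The set $\Gamma$ is not empty, since otherwise the sequence would converge in $\WW\setminus E$. We have $v(0)\in H$. By positivity of intersections this intersection is transverse, $v\cdot H=1$, and all bubbles miss $H$. In particular $r_i\to|\lim_{z\to0}z\hat v(z)|>0$. Take $u_0=v$ and one non-constant disc $u_j$ from each of $k$ trees. By \eqref{areaformula} we have $\lambda(\partial u_j)=\omega(u_j)>0$ for $j\geq1$, and $\lambda(\partial u_0)=\omega(u_0)-\pi<0$.
\end{proof}

\section{Counting the bubbles\label{bubbles}}

The second bubble point will come from the following lemma of Borsuk--Ulam type. It is related to the classical fact that the middle-dimensional fixed set of an involution is characteristic for the twisted intersection form, cf.\ \cite{ar71}.

\begin{lem}\label{parity}
Let $d\geq2$ be even, and let $V$ be a compact $2d$-manifold with a free circle action. Let $\nu'\co V\to\C^{d/2}$ be smooth and equivariant with $|\nu'|=1$ on $\partial V$. Let $f\co V\to S^d=\C^{d/2}\cup\{\infty\}$ be continuous, smooth where it is finite, and invariant on $\partial V$. Then $(f,\nu')\co\partial V\to S^d\times S^{d-1}$ has even degree.
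\end{lem}

\begin{proof}
After adding a constant to $f$ we find a regular value of the form $(0,a)$. Put $G=f+\nu'\co V\to S^d$. Let $(s(\tau),t(\tau))$, $\tau\in[0,1]$, be a smooth path that runs along straight segments from $(0,\pi)$ to $(2,\pi)$ and on to $(2,0)$, passing $s=1$ once and with $\dot s\neq0$. Define $\Phi\co V\times[0,1]\to S^d\times S^d$ by
\[
\Phi(x,\tau)=\big(G(x)-sa,\;G(\rme^{\rmi t}x)+sa\big).
\]
Its zero set is compact, and $\Phi$ is smooth near it. There are no zeros with $\tau=1$.

At a zero with $x\in\partial V$ we have $(1-\rme^{\rmi t})\nu'(x)=2sa$. This forces $s\leq1$, hence $t=\pi$, and then $s=1$, $\nu'(x)=a$ and $f(x)=0$. So the zeros on $\partial V\times[0,1]$ correspond to the preimages of $(0,a)$, and they are transverse.

At $\tau=0$ the free involution $x\mapsto\rme^{\rmi\pi}x$ interchanges the two components of $\Phi$. Near its zero set, $\Phi(\,\cdot\,,0)$ is therefore a section of a vector bundle over the quotient by this involution. Perturb it there to a transverse section. It then has an even number of zeros in $V$. Extend this to a small generic perturbation of $\Phi$ supported away from $\partial V\times[0,1]$ and $V\times\{1\}$. The zero set becomes a compact $1$-manifold, which has an even number of boundary points. Hence $(0,a)$ has an even number of preimages.
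\end{proof}

\begin{proof}[Proof of Theorem \ref{tool}]
By Lemmas \ref{degree} and \ref{gluing} the set $E$ has a compact neighbourhood in $\WW$. By Lemma \ref{compact} this neighbourhood contains $\{r\leq\varepsilon\}$ for small $\varepsilon$. Take for $\varepsilon$ a small regular value of $r$ and set $M=\{r\geq\varepsilon\}$. This is a smooth $(n+2m)$-manifold with a free circle action. Its boundary is compact and cobordant to $E$ in $\WW$, so
\begin{equation}\label{odd}
(\ev,\nu)\co\partial M\to L\times S^{2m-1}\quad\text{has odd degree.}
\end{equation}
The map $\ev$ sends each orbit to the boundary loop of the corresponding curve, which is contractible. On $\partial M$ these loops have small diameter. Averaging them in a tubular neighbourhood of $L$ in some Euclidean space shows that $\ev|_{\partial M}$ is homotopic to an invariant map. We change $\ev$ by a homotopy in a collar so that it is \emph{invariant on $\partial M$}.

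Suppose that the required discs do not exist. Then $\#\Gamma\leq k-1$ for every sequence as in Lemma \ref{compact}. Define the {\bf moments} $\beta=(\beta_1,\ldots,\beta_{k-1})\co M\to\C^{k-1}$ by
\[
\beta_j(v)=\int_Dz^j\,|\rmd v|^4,
\]
using the Euclidean metric and measure on $D$ and any metric on $Y$. They satisfy $\beta_j(\rme^{\rmi t}x)=\rme^{\rmi jt}\beta_j(x)$ for $x\in M$.

We claim that \emph{$\beta^{-1}(0)$ is compact}. Otherwise it contains a sequence $v_i$ as in Lemma \ref{compact}. Since area concentrates, the Cauchy--Schwarz inequality gives $\int_D|\rmd v_i|^4\to\infty$, whereas $\rmd v_i$ is bounded away from $\Gamma$. So a subsequence of the probability measures proportional to $|\rmd v_i|^4$ converges weakly to a probability measure $\sigma$ on $\Gamma$. It satisfies $\int z^j\,\rmd\sigma=0$ for $1\leq j\leq k-1$. The polynomial $P(z)=\prod_{\zeta\in\Gamma}(z-\zeta)$ has degree at most $k-1$, so
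\[
0=\int P\,\rmd\sigma=P(0).
\]
This contradicts $\Gamma\subset\partial D$ and proves the claim. We now derive a contradiction in each of the three cases.

\smallskip
(a) The claim says that $M$ is compact. As $(\ev,\nu)$ is defined on all of $M$, this contradicts \eqref{odd}. So the theorem holds for $k=1$. In particular the closed form $\lambda|_{TL}$ is not exact, and $b_1(L)>0$.

\smallskip
(b) Put $d=2m-2\geq2$, so that $d=n$ or $d=n-1$. After a generic unitary change of coordinates, $0$ is a regular value of the last component $\nu_m$ on $\partial M$. The functions $\beta=\beta_1$ and $\nu_m$ are sections of the same line bundle over $M/S^1$. Change $\beta$ on a compact set so that it equals $\nu_m$ near the boundary and is transverse to zero. Then $V=\beta^{-1}(0)$ is a compact invariant manifold of dimension $n+d$. Put $\nu'=(\nu_1,\ldots,\nu_{m-1})$. By \eqref{odd} the map
\[
(\ev,\nu')\co\partial V\to L\times S^{d-1}
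\]
has odd degree. If $d=n$, let $c\co L\to S^d$ collapse the complement of a coordinate ball. Then $f=c\circ\ev$ contradicts Lemma \ref{parity}.

Let $d=n-1$, so that $n\geq3$. As $b_1(L)>0$, there are a smooth map $\theta\co L\to\R/\Z$ and an embedded circle in $L$ on which $\theta$ has degree one. Lift $\theta$ to $\tilde\theta\co\tilde L\to\R$ on the associated infinite cyclic cover. A tubular neighbourhood of the circle lifts to a tube $\R\times D^d\subset\tilde L$. Projecting the tube to $D^d/\partial D^d$ and collapsing its complement gives a map $c\co\tilde L\to S^d$. Along each line $\R\times\{y\}$ the function $\tilde\theta$ runs from $-\infty$ to $\infty$. Hence $c$ has odd degree on every regular level of $\tilde\theta$.

Pull the cover back to $\tilde V\to V$, and let $\widetilde\ev\co\tilde V\to\tilde L$ be the lift of $\ev$. The circle action lifts to $\tilde V$, because orbits are mapped to contractible loops. The function
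\[
\Theta(x)=\frac1{2\pi}\int_0^{2\pi}\tilde\theta\big(\widetilde\ev(\rme^{\rmi t}x)\big)\,\rmd t
\]
on $\tilde V$ is invariant and equals $\tilde\theta\circ\widetilde\ev$ on the boundary. It is proper, since $V$ is compact and the generating deck transformation adds $1$ to it. Let $t_0$ be a regular value of $\Theta$, of $\Theta|_{\partial\tilde V}$ and of $\tilde\theta$. Then $V'=\Theta^{-1}(t_0)$ is a compact invariant $2d$-manifold. Its boundary is the transverse preimage of $\tilde\theta^{-1}(t_0)\times S^{d-1}$ under $(\widetilde\ev,\nu')|_{\partial\tilde V}$, so the degree over each component of this manifold is odd. Therefore $f=c\circ\widetilde\ev$ on $V'$ contradicts Lemma \ref{parity}.

\smallskip
(c) By (a) we may assume $m\geq2$. Now let $\tilde L$ be the universal cover and $\tilde M$ its pull-back under $\ev$. As before the action lifts. So the bundle $\tilde M\times_{\pi_1(L)}\tilde L\to M$, of which $\ev$ is a section, descends to $M/S^1$. Its fibre is contractible. Hence $\ev|_{\partial M}$ extends to a smooth invariant map $\overline\ev\co M\to L$ homotopic to $\ev$. Let $M_0$ be the preimage of a regular value of $\overline\ev$ and $\overline\ev|_{\partial M}$. The quotient $M_0/S^1$ has dimension $2m-1$. By \eqref{odd} the map $\bar\nu\co\partial M_0/S^1\to\CP^{m-1}$ induced by $\nu$ has odd degree.

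The family of boundary loops $M_0\times S^1\to L$ is homotopic to the constant map $(x,t)\mapsto\overline\ev(\rme^{\rmi t}x)$. So the pull-back of $TL$ to $M_0\times S^1$ is trivial. A trivialization of the totally real boundary condition canonically orients the determinant line of a Cauchy--Riemann operator on the disc \cite[Proposition 8.1.4]{fooo09}. Since $H\subset Y$ and $M_0\subset M$ are co-orientable, we can orient $M_0$ and $M_0/S^1$.

Let $\mathcal L\to M_0/S^1$ be the line bundle whose sections are the equivariant functions $M_0\to\C$. Then $\beta$ is a section of $\mathcal L\oplus\mathcal L^2\oplus\ldots\oplus\mathcal L^{m-1}$ with compact zero set. A compactly supported perturbation turns the zero set into a compact oriented $1$-manifold. So the Euler number of this bundle over $\partial M_0/S^1$ vanishes. But there $\mathcal L$ is the pull-back of the hyperplane bundle under $\bar\nu$, and the Euler number is $\pm(m-1)!\deg\bar\nu\neq0$.
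\end{proof}

\section{Bounding the area\label{area}}

\begin{thm}\label{capacity}
Let $n\geq2$. Then $a_L(Z^m)=\pi$ for $m\leq n/2$, and $a_L(Z^m)=\pi/2$ for $m>n/2$. In particular
\[
a_L(B)=\frac\pi2.
\]
\end{thm}

\begin{proof}
Apply Theorem \ref{tool} to $X=Z^m$ and a component of a closed Lagrangian submanifold $L$. One of the discs $u_1,\ldots,u_k$ has area in $(0,\pi/k)$. Case (a) gives $a_L(Z^m)\leq\pi$. If $m>n/2$, then $Z^m\subset Z^{\lfloor n/2\rfloor+1}$. The area of a disc in $\C^n$ depends only on its boundary, so case (b) gives $a_L(Z^m)\leq\pi/2$.

For the lower bounds we use the well-known Lagrangian submanifolds
\[
L_n(\rho)=\{\rho\,\rme^{\rmi\theta}q\,|\,\theta\in\R,\ q\in S^{n-1}\subset\R^n\},
\]
cf.\ \cite{sz13} for the ball. On $L_n(\rho)$ we have $\lambda_0=\frac12\rho^2\rmd\theta$, and the periods of $\rmd\theta$ form the group $\pi\Z$. So $\inf(L_n(\rho))=\pi\rho^2/2$. For $\rho<1$ this submanifold lies in $B\subset Z^m$, whence $a_L(Z^m)\geq\pi/2$.

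If $n=2l$, the functions
\begin{equation}\label{unitary}
z'_j=(z_{2j-1}+\rmi z_{2j})/\sqrt2,\qquad j=1,\ldots,l,
\end{equation}
are the first half of a system of unitary coordinates, and $|z'|^2=|z|^2/2$ for $z\in\R^n$. In these coordinates $L_n(\rho)\subset Z^l$ for all $\rho<\sqrt2$. If $n=2l+1$, multiply $L_{2l}(\rho)$ by a circle enclosing the area $\pi\rho^2/2$. In both cases we get $a_L(Z^m)\geq\pi$ for $m\leq l$.
\end{proof}

\begin{rem}
Case (c) gives $\inf(L)<\pi/m$ for every closed aspherical Lagrangian submanifold $L\subset Z^m$. For oriented spin manifolds the bound $\pi/m$ is due to Faisal and Li \cite{fl26}.
\end{rem}

\section{Bounding the length\label{length}}

Let $K\subset T^*Q$ be a compact fibrewise convex domain that contains the zero section in its interior and has smooth boundary transverse to the radial vector field. By a {\bf Finsler metric} we mean the support function $F(v)=\max_{p\in K}p(v)$ of such a domain. It need not be reversible. We call $K=D^*(F)Q$ its unit codisc bundle and $S=\partial K$ its unit cosphere bundle.

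Put $\alpha=\lambda_{\can}|_{TS}$, and identify $(K\setminus Q,\lambda_{\can})$ with $((-\infty,0]\times S,\rme^s\alpha)$. Fix an $s$-invariant almost complex structure $J_\alpha$ that sends $\partial_s$ to the Reeb vector field $R_\alpha$ and restricts to a $\rmd\alpha$-compatible structure on $\xi=\ker\alpha$.

The following lemma turns area into length. It is a homological version of the action-area inequality of \cite{zeh13}, in the spirit of the reverse isoperimetric inequalities of \cite{gs14,du16}.

\begin{lem}\label{reverse}
There is a constant $C$, depending only on $F$ and $J_\alpha$, with the following property. Let $K$ be a domain in a symplectic manifold, and let $J$ be a tame almost complex structure equal to $J_\alpha$ on $[-T,0]\times S$. If $u$ is a $J$-holomorphic disc whose boundary lies on $Q$ and is non-zero in $H_1(Q;\R)$, then
\[
\sys(F)\leq\big(1+C/\sqrt T\big)\,\omega(u).
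\]
\end{lem}

\begin{proof}
Let $\Pi\co T^*Q\to Q$ be the projection. At $p\in S$ the vector $\Pi_*R_\alpha$, viewed as a linear function on the fibre, takes the value $1$ at $p$ and vanishes on the tangent space to the fibre of $S$. By convexity $F(\Pi_*R_\alpha)=1$. Choose $C$ such that $F(\Pi_*\eta)^2\leq C^2\rmd\alpha(\eta,J_\alpha\eta)$ for all $\eta\in\xi$.

Put $a=\omega(u)$, $\Omega=u^{-1}((-T,0)\times S)$ and $h=s\circ u$ on $\Omega$. For a regular value $s$ of $h$ the surface $\Sigma_s=u^{-1}(\rme^sK)$ has oriented boundary $\partial D\sqcup\gamma_s$, where $\gamma_s=h^{-1}(s)$. By Stokes's theorem
\[
A(s):=\int_{\gamma_s}u^*\alpha=\rme^{-s}\int_{\Sigma_s}u^*\omega\in[0,\rme^{-s}a].
\]
On $\Omega$ the form $u^*\rmd\alpha$ is non-negative; write its density as $\varrho^2$ with $\varrho\geq0$. Thus $A$ is non-decreasing, which gives $A\leq a$ and $\int_\Omega\varrho^2\leq a$. Because $\alpha\circ J_\alpha=\rmd s$, the form $u^*\alpha$ takes the value $|\nabla h|$ on the positive unit tangent of $\gamma_s$. By the coarea formula
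\[
\int_\Omega|\nabla h|^2=\int_{-T}^0A(s)\,\rmd s\leq Ta.
\]

Split the tangent vector of $u|_{\gamma_s}$ into its Reeb and $\xi$-components. As $F$ is subadditive, the cycle $\Pi\circ u|_{\gamma_s}$ has length at most $A(s)+C\int_{\gamma_s}\varrho$. Moreover,
\[
\int_{-T}^0\Big(\int_{\gamma_s}\varrho\Big)\rmd s=\int_\Omega\varrho\,|\nabla h|\leq a\sqrt T.
\]
So for some regular value $s$ the length is at most $a(1+C/\sqrt T)$. Via $\Pi\circ u|_{\Sigma_s}$ the cycle is homologous to $-\partial u$. Hence one of its components is non-zero in $H_1(Q;\R)$.
\end{proof}

\begin{thm}\label{main}
Let $(Q,F)$ be a closed connected Finsler manifold of dimension $n\geq2$. Suppose that a neighbourhood of its unit cosphere bundle embeds symplectically into $Z^m$. Then $b_1(Q)>0$ and
\begin{itemize}
\item[(a)] $\sys(F)\leq\pi/2$;
\item[(b)] $\sys(F)\leq\pi/3$ if $m>n/2$;
\item[(c)] $\sys(F)\leq\pi/(m+1)$ if $Q$ is aspherical.
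\end{itemize}
\end{thm}

\begin{proof}
In (b) we may assume $m=\lfloor n/2\rfloor+1$. Identify a neighbourhood of $S$ with its image. Since $S$ is connected, it bounds a compact domain $W\subset Z^m$. The form $\lambda_0-\lambda_{\can}$ is closed near $S$, and $n\geq2$, so
\[
\int_{\partial W}\alpha\wedge(\rmd\alpha)^{n-1}
=\int_{\partial W}\lambda_0\wedge(\rmd\lambda_0)^{n-1}>0.
\]
Thus $\partial_s$ points out of $W$, and $X=(Z^m\setminus\Int W)\cup_SK$ is a symplectic manifold.

We check that $X$ has a primitive as in Section \ref{discs}. Unless $Q$ is the $2$-torus, the map $H^1(Q;\R)\to H^1(S;\R)$ is onto. This is clear for $n\geq3$, and for the other surfaces the fibre of $S$ is a torsion class. So $\lambda_0-\lambda_{\can}$ extends from a collar of $S$ to a closed form on $K$, and $\lambda_0$ extends to a primitive on $X$.

For the $2$-torus consider $X'=(\C^2\setminus\Int W)\cup_SK$. A symplectic $4$-manifold that is standard at infinity is a blow-up of $\C^2$ at finitely many points \cite{gr85,mcd90}. Both pieces of $X'$ have zero intersection form, so the signature of $X'$ vanishes by Novikov additivity. Hence there are no blow-ups, and $X'$ is exact. The complement of a compact convex set in $\C^2$ is simply connected, so the primitive can be chosen equal to $\lambda_0$ outside a compact subset of $Z^m$.

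Now apply Theorem \ref{tool} to the zero section $L=Q$, with $N=[-T,0]\times S$ and $J_N=J_\alpha$. The closed form $\lambda|_{TL}$ has a non-zero integral over each $\partial u_j$. So Lemma \ref{reverse} applies to all $k+1$ discs, and
\[
(k+1)\sys(F)\leq\big(1+C/\sqrt T\big)\,\pi.
\]
Let $T\to\infty$.
\end{proof}

\begin{prop}\label{sharp}
Let $n\geq2$ and $1\leq m\leq n$. For each of the following conditions there is a closed Riemannian $n$-manifold $(Q,g)$ that satisfies it and whose open unit codisc bundle embeds symplectically into $Z^m$:
\begin{itemize}
\item[(a)] $\inf(g)=\pi/2$, provided $m\leq n/2$;
\item[(b)] $\inf(g)=\pi/3$;
\item[(c)] $\inf(g)=\pi/(m+1)$, and $Q$ is a flat torus.
\end{itemize}
Hence Theorem \ref{main} is optimal for all $m$ and $n$.
\end{prop}

\begin{proof}
Taking the Riemannian product with a long circle does not change $\inf(g)$, and the codisc bundle of a circle embeds into $\C$. So we may assume $n=2m$ in (a) and $n=m$ in (c).

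For (a) and (b) let $Q$ be the quotient of $\R\times S^{n-1}$ by $(\theta,q)\mapsto(\theta+\pi,-q)$. Write covectors as $\tau\,\rmd\theta+p\,\rmd q$ with $p\perp q$. On the cone $\{|p|<\tau\}\subset T^*Q$ define
\[
\psi=\rme^{\rmi\theta}(xq+\rmi y),\qquad
x=\Big(\tau+\sqrt{\tau^2-|p|^2}\Big)^{1/2},\qquad y=-p/x.
\]
Then $|\psi|^2=x^2+|y|^2=2\tau$ and $\psi^*\lambda_0=\tau\,\rmd\theta+p\,\rmd q$. Since $x>|y|$, the number $\sum_j\psi_j^2=\rme^{2\rmi\theta}(x^2-|y|^2)$ determines $\theta$ modulo $\pi$. It follows that $\psi$ is injective, hence a symplectic embedding.

Consider $g=a^2\rmd\theta^2+b^2g_{S^{n-1}}$ and put $c=\sqrt{a^2+b^2}$. The closed geodesics have lengths $\pi\sqrt{i^2a^2+j^2b^2}$ with integers $i\equiv j$ modulo $2$. So
\[
\inf(g)=\pi\min(2a,2b,c).
\]
Translate the open unit codisc bundle by the closed form $c\,\rmd\theta$. The result is $\{(\tau-c)^2/a^2+|p|^2/b^2<1\}$. On this set the Cauchy--Schwarz inequality gives
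\[
|p|<\tau,\qquad \tau<c+a,\qquad \tau+|p|<2c.
\]
For (b) take $a=1/6$ and $b=\sqrt3/6$. Then $c=1/3$ and $|\psi|^2<1$. For (a) take $a=b=1/\sqrt8$. Then $c=1/2$, and the coordinates \eqref{unitary} of $\psi$ satisfy
\[
|z'|^2\leq\tfrac12(x+|y|)^2=\tau+|p|<1.
\]

For (c) give $T^m=\R^m/\Z^m$ the flat metric
\[
|v|^2=\frac{\pi^2}{m(m+1)^2}\sum_{0\leq i<j\leq m}(v_i-v_j)^2,\qquad v_0:=0.
\]
For a non-zero integer vector at least $m$ terms of the sum are non-zero. So the standard basis vectors and $(1,\ldots,1)$ are shortest, of length $\pi/(m+1)$. On the open unit codisc bundle all $|p_j|$ and $|p_1+\ldots+p_m|$ are therefore less than $\pi/(m+1)$. Action-angle coordinates with $\pi|z_j|^2=p_j+\pi/(m+1)$ embed it into $B^{2m}$.
\end{proof}

Finally we replace the cylinder by a displaceability condition. The {\bf displacement energy} $e(K)$ of a compact set $K\subset\C^n$ is the infimum of $\int_0^1(\max G_t-\min G_t)\,\rmd t$ over all compactly supported Hamiltonians $G_t$ whose flow $\phi_t$ satisfies $\phi_1(K)\cap K=\emptyset$. We adapt Polterovich's figure-eight construction \cite{po93}. Using a Whitney $2$-sphere instead of the figure eight avoids the loss of a factor $2$, and the additional sphere does not affect the homological systole.

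\begin{cor}\label{displace}
Every symplectically embedded copy $K\subset\C^n$ of $D^*(F)Q$ satisfies
\[
2\sys(F)\leq e(K).
\]
\end{cor}

\begin{proof}
By scaling it suffices to show that $e(K)<\pi$ implies $\sys(F)\leq\pi/2$. Choose $G_t$ of energy less than $\pi$, vanishing for $t$ near $0$ and $1$, such that $\phi_1$ displaces the closure of a bounded open neighbourhood $U$ of $K$.

The points $(t,h)$ with $0<t<1$ and $\min G_t\leq h\leq\max G_t$ lie in the union of the axis $\{h=0\}$ and a smooth closed disc in $(0,1)\times\R$ of area less than $\pi$. We choose the disc to meet the axis in an interval, with boundary transverse to the axis. Embed this disc into the half-disc $\{c\in\C\,|\,|c|<\sqrt2,\ \operatorname{Re}c>0\}$, which has area $\pi$, so that the area form pulls back to $\rmd t\wedge\rmd h$. Extend the embedding along the rest of the axis by two disjoint arcs in the half-disc that end by running into $0$ along different rays with unit speed. Call the resulting map $\sigma$.

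Let $(t,\vartheta)\in[0,1]\times\R/2\pi\Z$ be polar coordinates on $S^2$, and define
\[
\Psi\co U\times S^2\to\C^{n+2},\qquad
\Psi(y,t,\vartheta)=\Big(\frac{c\,\rme^{\rmi\vartheta}}{\sqrt2},\frac{c\,\rme^{-\rmi\vartheta}}{\sqrt2},\phi_t(y)\Big),
\]
where $c=\sigma(t,h)$ and $h=G_t(\phi_t(y))$. The image lies in the unit cylinder. Away from the poles one recovers $c$, $\vartheta$, $t$ and $y$ smoothly from $\Psi$, starting with the product of the first two coordinates. Near each pole these two coordinates form a linear embedding of $\R^2$. The two poles have disjoint images because $\phi_1$ displaces $\overline U$. So $\Psi$ is an embedding.

With the convention $i_{X_G}\omega=-\rmd G$, the last component of $\Psi$ pulls the symplectic form back to $\omega|_U-\rmd t\wedge\rmd h$. The first two contribute $\rmd t\wedge\rmd h$. Thus $\Psi^*\omega=\omega|_U$, and $\Psi$ is coisotropic, as is the inclusion $U\times S^2\subset U\times T^*S^2$. Two coisotropic embeddings that induce the same $2$-form have symplectomorphic neighbourhoods \cite{go82}. Hence a neighbourhood of $K\times S^2$ in $T^*(Q\times S^2)$ embeds symplectically into the unit cylinder.

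Let $F^*$ be the fibrewise gauge function of $K$. Let $\chi$ be smooth, convex, zero near $0$, with $\chi(1)=1$. For small $\delta>0$ the neighbourhood contains
\[
K'=\big\{(y,\eta)\in T^*Q\times T^*S^2\,\big|\,\chi(F^*(y))+|\eta|^2/\delta^2\leq1\big\}.
\]
This is the unit codisc bundle of a Finsler metric $F'$ on $Q\times S^2$. Since $K\times S^2\subset K'$, the projection to $Q$ does not increase lengths. It is an isomorphism on $H_1$. So Theorem \ref{main} gives $\sys(F)\leq\sys(F')\leq\pi/2$.
\end{proof}

\begin{rem}
Compact subsets of $Z$ have displacement energy at most $\pi$. By Proposition \ref{sharp} the factor $2$ is therefore optimal for every $n\geq2$.
\end{rem}

\end{document}
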